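# The theorems of Hartogs and Shcherbina on almost complex manifolds

Claude

*Autonomous unpublished manuscript*

AMS classification: 32Q60, 32Q65, 32U30, 32Q45.

## 0. Introduction

*0.1. Pluripolar surfaces.*

Throughout, $(X,J)$ is a smooth almost complex manifold of real dimension $2n\ge4$, with $J$ smooth. A set is *pluripolar* if, near each of its points, it is contained in $\{\psi=-\infty\}$ for some plurisubharmonic function $\psi\not\equiv-\infty$.

Nishino asked whether a continuous function with pluripolar graph must be holomorphic. Shcherbina [Sh] proved that it must. We study the same problem when $J$ is not integrable.

One direction is known. $J$-holomorphic curves, and more generally $J$-complex submanifolds, are pluripolar (Rosay [Ro], Elkhadhra [El]). The converse results we know of all assume differentiability. Rosay observed that a smooth pluripolar surface in dimension 4 is a $J$-holomorphic curve, and Sukhov [Su] showed that subsets of full measure in generic submanifolds are not pluripolar. These arguments start from a tangent plane that is not complex. Shcherbina's argument needs no tangent plane, but it relies on polynomial hulls, and a general $J$ has no nonconstant holomorphic functions.

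In dimension 4 we solve the problem without even assuming that the surface is a graph.

**Theorem 1.** *Let $X$ have real dimension 4, and let $M$ be a closed subset of $X$ which is a topological surface without boundary. If $M$ is pluripolar, then it is a $J$-holomorphic curve: near each of its points it is the image of an injective $J$-holomorphic disc. In particular $M$ is smooth outside a discrete set.*

Singular points do occur, as the cusp $\zeta\mapsto(\zeta^2,\zeta^3)$ shows. No local flatness is assumed. Stokes' theorem gives the following consequence.

**Corollary 1.** *If $\dim X=4$ and $J$ is tamed by an exact symplectic form, then no compact topological surface in $X$ is pluripolar.*

*0.2. Continuous graphs in any dimension.*

Call a smooth chart $(z,w)\in G\times\Delta\subset\mathbb R^{2n-2}\times\mathbb C$ *adapted* if each map $w\mapsto(z,w)$ is $J$-holomorphic. Such charts exist near every point. The projection to $G$ is not required to be holomorphic in any sense. A closed set $M\subset X$ is a *continuous graph* if each of its points lies in an adapted chart in which $M=\{w=f(z)\}$, with $f:G\to\Delta$ continuous.

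In $\mathbb C^n$, Hartogs [Ha] proved that a continuous graph with pseudoconvex complement is holomorphic. For almost complex structures, Ivashkovich and Rosay [I-R, Theorem 2] characterized the $J$-complex hypersurfaces among the $\mathcal C^3$ submanifolds of codimension 2 by means of the Kobayashi distance. The next theorem extends both results, as well as Shcherbina's.

**Theorem 2.** *For a continuous graph $M\subset X$ the following are equivalent.*

*(a) $M$ is a smooth $J$-complex hypersurface.*

*(b) $M$ is pluripolar.*

*(c) Each point of $M$ has a neighborhood $V$ such that no sequence in $V\setminus M$ converging to a point of $M\cap V$ is bounded for the Kobayashi distance of $V\setminus M$.*

*(d) $M$ is pseudoconcave in the sense of Definition 1.1.*

A generic structure with $n\ge3$ has no germ of complex hypersurface (Kruglikov [Kr]). Hence:

**Corollary 2.** *For a generic almost complex structure in dimension at least 6, no nonempty continuous graph satisfies (b), (c) or (d).*

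The codimension matters. For any continuous $g$, the surface $\{(z,0,g(z))\}\subset\mathbb C^3$ is pluripolar. We do not know whether Theorem 1 extends to all topological submanifolds of codimension 2 when $n\ge3$.

*0.3. The method.*

We first show that a pluripolar topological submanifold of codimension 2 is pseudoconcave. Playing linking numbers against plurisubharmonic hulls is an idea found in Alexander [Al], Forstnerič [Fo] and Shcherbina [Sh]. We replace the hull by a gradient flow, so that only the Andreotti–Frankel bound on Morse indices is needed.

For a graph, pseudoconcavity then turns into an elliptic equation for each of $\operatorname{Re}f$ and $\operatorname{Im}f$, satisfied in the viscosity sense. Its nonlinear term is only quadratic in the gradient, and this yields regularity. For a surface, we reduce to graphs by projecting along the pencil of discs through a point where $\psi$ is finite.

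The paper is arranged as follows.

1. §1 collects facts about Levi forms and discs.
2. In §2 we show that pluripolar submanifolds of codimension 2 are pseudoconcave.
3. §3 contains a regularity lemma.
4. Theorem 2 is proved in §4.
5. Theorem 1 is proved in §5.

## §1. Notation and preliminaries

**1.a. The Levi form.**

A *disc* is a $J$-holomorphic map from the unit disc $\mathbb D$ into $X$. For a smooth function $r$, put $d^c_Jr=-dr\circ J$ and $L_r(Y)=dd^c_Jr(Y,JY)$. This is a Hermitian form in $Y$. For a disc $u$ one has $\Delta(r\circ u)=L_r(u_x)$ [I-R, Lemma 1.2]. Differentiating $u_y=J(u)u_x$ gives, in any chart,

$$L_r(Y)=D^2r(Y,Y)+D^2r(JY,JY)+dr(\Gamma(Y,Y)).\tag{1.1}$$

Here $\Gamma$ is a smooth symmetric bilinear map, independent of $r$, with $\Delta u=\Gamma(u_x,u_x)$ for all discs. Also

$$L_{\theta\circ r}(Y)=\theta'(r)L_r(Y)+\theta''(r)\big(dr(Y)^2+dr(JY)^2\big).\tag{1.2}$$

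We say that $Y$ is *complex tangent for $r$* if $dr(Y)=dr(JY)=0$.

**Definition 1.1.** A closed set $M$ is *pseudoconcave* if the following holds. Whenever $r$ is smooth near $p\in M$, $dr(p)\ne0$, and $r|_M$ has a local maximum at $p$, we have $L_r(Y)\le0$ for every vector $Y$ at $p$ that is complex tangent for $r$.

**1.b. Known facts.**

An upper semicontinuous function is plurisubharmonic if its composition with every disc is subharmonic or $\equiv-\infty$. We use the following results.

**(F1)** In coordinates $x$ centered at a point, $|x|^2$ is strictly plurisubharmonic near $0$. If $J(0)$ is standard, then Chirka's function $\log|x|+A|x|$ is plurisubharmonic near $0$ for large $A$ [I-R, Lemmas 1.3 and 1.4].

**(F2)** Every neighborhood $V$ of a point contains a smaller one, any two points of which lie on a disc in $V$ (Debalme; see [I-R, Proposition A1]).

**(F3)** On an almost complex manifold with a smooth strictly plurisubharmonic exhaustion, every plurisubharmonic function is a decreasing limit of smooth strictly plurisubharmonic functions [H-L-P].

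**(F4)** Suppose $r(p)=0$, $dr(p)\ne0$, and $L_r(Y)>0$ for a complex tangent vector $Y$ at $p$. Then every neighborhood of $p$ contains a continuous family of discs $u_t$, $0\le t\le1$, with $u_0(0)=p$ and $r(u_t(\zeta))>0$ for $(t,\zeta)\ne(0,0)$ [I-R, Proposition 5.1].

By (F2), the interior of $\{\psi=-\infty\}$ is closed. So if $\psi\not\equiv-\infty$ on a domain, then $\psi$ is finite on a dense subset.

**1.c. Loops and pencils.**

**Lemma 1.1.** *Let $\psi$ be plurisubharmonic on an open set $O$ and finite on a dense subset. Every loop in $O$ is freely homotopic in $O$ to a loop on which $\psi$ is bounded below.*

**Proof.** Subdivide the loop finely and move the subdivision points slightly, so that $\psi$ is finite at each of them. By (F2), consecutive points lie on a disc contained in a small ball in $O$. It therefore suffices to show the following. If $v$ is subharmonic on $\mathbb D$ and finite at $\zeta_1$ and $\zeta_2$, then these points are joined by a path on which $v$ is bounded below.

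On a smaller disc containing both points, $v$ is the sum of a bounded function and the logarithmic potential of a finite measure $\mu$. If $\zeta$ is on the line through $\zeta_1$ with direction $\theta$, then

$$\log|\zeta-\tau|\ \ge\ \log|\zeta_1-\tau|+\log\big|\sin(\theta-\arg(\tau-\zeta_1))\big|.$$

The first term on the right is $\mu$-integrable in $\tau$ because $v(\zeta_1)>-\infty$. The second is $\mu$-integrable for almost every $\theta$, by Fubini's theorem. So, within the smaller disc, $v$ is bounded below on almost every line through $\zeta_1$, and likewise through $\zeta_2$. Choose two such lines that meet in the smaller disc. Q.E.D.

**Lemma 1.2.** *Let $\psi\not\equiv-\infty$ be plurisubharmonic on a connected neighborhood of $p$. There is an adapted chart around $p$ such that $\psi(z,\cdot)\not\equiv-\infty$ for every $z$.*

**Proof.** Take coordinates in $\mathbb C^n$ with $p=0$ and $J(0)$ standard. After a dilation, $\psi$ is defined on a large ball, on which $J$ is as close as we wish to the standard structure in $\mathcal C^3$. Discs are the solutions of $u_{\bar\zeta}+Q(u)u_\zeta=0$, with $Q$ small and real linear. Let $T$ be the Cauchy–Green operator and, as in [I-R, §1.e], put

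$$\Psi(u)=u+T(Q(u)u_\zeta)-T(Q(u)u_\zeta)(0).$$

On a fixed ball of $\mathcal C^{1,1/2}(\overline{\mathbb D},\mathbb C^n)$, the map $\Psi$ is smooth and $\mathcal C^1$-close to the identity. It preserves the value at $0$, and $u$ is $J$-holomorphic exactly when $\Psi(u)$ is holomorphic.

Choose a point $o$ close to $(0,\dots,0,-\tfrac12)$ with $\psi(o)>-\infty$. For $z\in\mathbb C^{n-1}$ with $|z|<1$, let

$$u_z=\Psi^{-1}\big(w\mapsto o+w(z,1)\big).$$

The map $(z,w)\mapsto u_z(w)$ is smooth by elliptic regularity. It is $\mathcal C^1$-close to $(z,w)\mapsto(wz,w-\frac12)$. Hence it is a diffeomorphism from a neighborhood of $(0,\frac12)$ onto a neighborhood of $p$, and this is an adapted chart. Each function $\psi\circ u_z$ is subharmonic on $\mathbb D$ and finite at $0$, so it is not identically $-\infty$ on any open set. Q.E.D.

## §2. Pluripolar submanifolds are pseudoconcave

**Proposition 2.1.** *A closed pluripolar topological submanifold $M\subset X$ of dimension $2n-2$ is pseudoconcave.*

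**Proof.** Suppose that $r$, $p$ and $Y$ violate Definition 1.1, and normalize $r(p)=0$.

*Step 1. Normalization.* Let $E\subset T_pX$ be the complex 2-plane spanned by $Y$ and by a vector that is not complex tangent for $r$. By (1.2), the Levi form of $r+Kr^2$ is positive definite on $E$ for large $K$. This function is still $\le0$ on $M$ near $p$. Subtract a small multiple of the squared distance to $p$, and call the result $r$ again.

Take real coordinates $x$ centered at $p$ with $x_1=r$, and let $B_s$ denote the ball of radius $s$. For small $R$ the following hold on $B_{3R}$:

- $L_r$ is positive definite on a complex 2-plane $E_x$ at each point $x$;
- $r<0$ on $M\setminus\{p\}$;
- $|x|^2$ is strictly plurisubharmonic;
- there is a plurisubharmonic $\psi\not\equiv-\infty$ with $\psi=-\infty$ on $M$ and $\psi<0$ on $\overline B_R$.

Choose $0<\varepsilon<R/4$ so that $r<-3\varepsilon$ on $M\cap\partial B_R$.

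*Step 2. A linking loop.* Consider the convex open sets

$$\Omega=B_R\cap\{r>-\varepsilon\}\ \subset\ \Omega'=B_{2R}\cap\{r>-3\varepsilon\}.$$

With $\mathbb Z/2$ coefficients, Alexander duality gives

$$H_1(\Omega\setminus M)\cong H_2(\Omega,\Omega\setminus M)\cong H_c^{2n-2}(M\cap\Omega).$$

The same holds for $\Omega'$, compatibly with the inclusion. The map $H_c^{2n-2}(M\cap\Omega)\to H_c^{2n-2}(M\cap\Omega')$ is not zero, since it sends the generator for the component through $p$ to the corresponding generator.

Hence there is a loop $\ell$ in $\Omega\setminus M$ that is not contractible in $\Omega'\setminus M$. By Lemma 1.1 we may assume that $\psi$ is bounded below on $\ell$. Fix $t>0$ so small that $r+t\psi>-\varepsilon$ on $\ell$.

*Step 3. A Morse function.* By (F3) there are smooth strictly plurisubharmonic functions $\psi_k\downarrow\psi$ on $B_{3R}$. By compactness, for large $k$ we have $\psi_k<0$ on $\overline B_R$ and $t\psi_k<-3\varepsilon$ on $M\cap\overline B_R$. Fix such a $k$ and put

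$$\Phi=r+t\psi_k+\varepsilon\,e^{A(|x|^2-R^2)}\qquad\text{on }\overline B_R.$$

The last term is plurisubharmonic and takes values in $(0,\varepsilon]$. For large $A$ we obtain:

(i) $\Phi>-\varepsilon$ on $\ell$, and $\Phi<-\varepsilon$ on $M$;

(ii) $\Phi<r+\varepsilon$;

(iii) $L_\Phi$ is positive definite on each $E_x$;

(iv) the outward radial derivative of $\Phi$ is positive on $\partial B_R$.

These conditions survive a $\mathcal C^2$-small perturbation, so we may take $\Phi$ to be a Morse function.

At a critical point, (1.1) reads $L_\Phi(Y)=D^2\Phi(Y,Y)+D^2\Phi(JY,JY)$. Every real hyperplane contains a complex line of $E_x$. By (iii), $D^2\Phi$ cannot be negative definite on a hyperplane. Thus every critical point has index at most $2n-2$.

*Step 4. Flowing the loop away.* Let $W=\{\Phi>-\varepsilon\}\subset\overline B_R$. By (i) and (ii),

$$\ell\subset W\subset\{r>-2\varepsilon\}\setminus M.$$

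The points whose ascending gradient line converges to a critical point form finitely many immersed manifolds of dimension at most $2n-2$. After a small homotopy in $W\cap B_R$, the loop $\ell$ is smooth and avoids them.

The ascending line from each point of $\ell$ then stays in $W$ and reaches $\partial B_R$ in finite time. By (iv) it arrives transversally, so the arrival time is continuous. Therefore $\ell$ is homotopic in $W$ to a loop in the spherical cap $\partial B_R\cap\{x_1>-2\varepsilon\}$. This cap is contractible and is contained in $\Omega'\setminus M$. So $\ell$ is contractible in $\Omega'\setminus M$, contrary to Step 2. Q.E.D.

## §3. A regularity lemma

Recall that a continuous function $h$ satisfies $a^{ij}h_{ij}\ge b(x,Dh)$ *in the viscosity sense* if $a^{ij}\varphi_{ij}\ge b(x,D\varphi)$ at every local maximum of $h-\varphi$, for all smooth $\varphi$. The opposite inequality is tested at local minima. Using $\mathcal C^2$ test functions gives the same notion.

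The next lemma is of a standard type. We prove it by Caffarelli's compactness method [C-C].

**Lemma 3.1.** *Let $(a^{ij})$ be continuous and positive definite on an open set in $\mathbb R^d$. Let $h$ be continuous and satisfy, in the viscosity sense,*

$$-C(1+|Dh|^2)\le a^{ij}h_{ij}\le C(1+|Dh|^2).\tag{3.1}$$

*Then $h$ is locally of class $\mathcal C^{1,1/2}$.*

**Proof.** Let $S_\varepsilon$ be the set of continuous functions $v$ on $B_1$, with $|v|\le1$, that satisfy (3.1) with $C=\varepsilon$ for some continuous matrix $a$ with $\|a-I\|\le\varepsilon$.

*Equicontinuity.* Let $\varepsilon\le\frac14$ and $v\in S_\varepsilon$. On a ball of radius $s$ in $B_1$, let $v^*$ be either $v-\inf v$ or $\sup v-v$. Since $a\ge\varepsilon I$, the function $g=1-e^{-v^*}$ satisfies $a^{ij}g_{ij}\le\varepsilon$. It is nonnegative and comparable to $v^*$.

For one of the two choices, $v^*\ge\frac12\operatorname{osc}v$ on at least half of a smaller concentric ball. Apply the Krylov–Safonov weak Harnack inequality [C-C, Theorem 4.8] to that $g$. We get

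$$\operatorname{osc}_{B_{cs}}v\le\theta\operatorname{osc}_{B_s}v+C's^2,$$

with $c,\theta<1$ and $C'$ depending only on $d$. So $S_{1/4}$ is equicontinuous on compact subsets of $B_1$.

*Approximation.* If $v_k\in S_{\varepsilon_k}$ with $\varepsilon_k\to0$, a subsequence converges locally uniformly to a harmonic function $v$ with $|v|\le1$. The first order Taylor polynomial $l$ of $v$ at $0$ satisfies $|Dl|\le K$ and $|v-l|\le K|x|^2$ on $B_{1/2}$, where $K=K(d)$.

Fix $\rho\le\frac12$ with $K\rho^2\le\frac12\rho^{3/2}$. By compactness there is $\varepsilon>0$ such that every $v\in S_\varepsilon$ admits an affine function $l$ with

$$|Dl|\le K,\qquad |v-l|\le\rho^{3/2}\ \text{ on }B_\rho.\tag{3.2}$$

*Iteration.* Put $K'=K/(1-\sqrt\rho)$ and $\varepsilon'=\varepsilon/(2+2K'^2)$, and let $v\in S_{\varepsilon'}$. We construct affine functions $l_k$, with $l_0=0$ and $|Dl_{k+1}-Dl_k|\le K\rho^{k/2}$, such that

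$$v_k(x)=\rho^{-3k/2}(v-l_k)(\rho^kx)$$

satisfies $|v_k|\le1$ on $B_1$. Given $l_k$, we have $|Dl_k|\le K'$. So $v_k$ satisfies (3.1) with the bound

$$\varepsilon'\rho^{k/2}\big(1+2K'^2+2|Dv_k|^2\big)\le\varepsilon(1+|Dv_k|^2).$$

Thus $v_k\in S_\varepsilon$, and (3.2) provides $l_{k+1}$. The limit $l_\infty$ satisfies $|v(x)-l_\infty(x)|\le C''|x|^{3/2}$, with a uniform constant.

Finally, given $x_0$, make a linear change of variables so that $a(x_0)=I$, and let

$$v(x)=\sigma^{-1}\big(h(x_0+sx)-h(x_0)\big).$$

This function satisfies (3.1) with a bound $C_1(s^2/\sigma+\sigma|Dv|^2)$. Choose first $\sigma$ and then $s$ small. By continuity of $h$ and $a$ we get $v\in S_{\varepsilon'}$, uniformly for $x_0$ in a compact set. The resulting uniform first order expansions show that $h\in\mathcal C^{1,1/2}$. Q.E.D.

## §4. Continuous graphs

**4.a. The equation of a pseudoconcave graph.**

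In an adapted chart, write tangent vectors as $(\xi,\eta)\in\mathbb R^{2n-2}\times\mathbb C$. The vertical discs are $J$-holomorphic, so

$$J(\xi,\eta)=(J_0\xi,\ B\xi+i\eta),\qquad J_0^2=-I,\tag{4.1}$$

where $J_0$ and $B$ depend smoothly on $(z,w)$. The maps $\zeta\mapsto(z,w+\zeta\eta)$ are $J$-holomorphic and have zero Laplacian. By polarization,

$$\Gamma(Y,Y')=0\quad\text{whenever }Y\text{ and }Y'\text{ are both vertical.}\tag{4.2}$$

**Proposition 4.1.** *A pseudoconcave continuous graph is a smooth $J$-complex hypersurface.*

**Proof.** Let $M=\{w=f(z)\}$. Fix $\tau\in\{1,-i\}$ and put $h=\operatorname{Re}(\tau f)$. For a smooth function $\varphi(z)$, consider

$$r=\operatorname{Re}(\tau w)-\varphi(z),\qquad P=d\varphi(z).$$

By (4.1), the vector $Y=(\xi,\eta)$ is complex tangent for $r$ if and only if

$$\operatorname{Re}(\tau\eta)=P\xi,\qquad \operatorname{Re}(i\tau\eta)=PJ_0\xi-\operatorname{Re}(\tau B\xi).$$

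For given $\xi$ these equations determine $\eta$, as an affine function of $P$. By (1.1),

$$L_r(Y)=-D^2\varphi(\xi,\xi)-D^2\varphi(J_0\xi,J_0\xi)+dr(\Gamma(Y,Y)).$$

By (4.2), $\Gamma(Y,Y)$ is affine in $\eta$. So the last term is a polynomial of degree at most 2 in $P$.

Let $Y_1,\dots,Y_{2n-2}$ be the complex tangent vectors over the standard basis of $\mathbb R^{2n-2}$. Summing gives

$$\sum_kL_r(Y_k)=-a^{ij}(z,w)\varphi_{ij}+b_\tau(z,w,P),\qquad a=I+J_0J_0^{T}.$$

Here $b_\tau$ has degree at most 2 in $P$, with coefficients that are smooth in $(z,w)$ and independent of $\varphi$.

If $h-\varphi$ has a local maximum at $z$, then $r|_M$ has a local maximum at $(z,f(z))$, and the sum is $\le0$ there. At a local minimum we apply Definition 1.1 to $-r$, and the sum is $\ge0$. In other words,

$$a^{ij}(z,f(z))\,h_{ij}=b_\tau(z,f(z),Dh)\tag{4.3}$$

holds in the viscosity sense.

Lemma 3.1 applies to $\operatorname{Re}f$ and to $\operatorname{Im}f$, so $f\in\mathcal C^{1,1/2}$. We can now read (4.3) as a linear equation whose coefficients and right hand side are in $\mathcal C^{1/2}$. On a small ball, Schauder theory gives a classical solution $\tilde h$ with the same boundary values as $h$. Testing with $\tilde h\pm\delta|z|^2$ shows that $h=\tilde h$. Hence $f\in\mathcal C^{2,1/2}$, and by repeating Schauder's estimates, $f$ is smooth.

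It remains to see that the tangent spaces are complex, and here we argue as in [I-R, §5]. Suppose $Y\in T_pM$ and $JY\notin T_pM$. Choose local defining functions $r_1,r_2$ of $M$ with $dr_1(JY)=0$ and $dr_2(JY)=1$. Then $r=r_1+Kr_2^2$ vanishes on $M$, and $Y$ is complex tangent for $r$. By (1.2), $L_r(Y)=L_{r_1}(Y)+2K$. This is positive for large $K$, which contradicts pseudoconcavity. Q.E.D.

**4.b. Proof of Theorem 2.**

Proposition 2.1 gives (b)⇒(d), and Proposition 4.1 gives (d)⇒(a). The implication (a)⇒(c) is [I-R, Theorem 2], applied in a small ball.

*(c)⇒(d).* Suppose that $r$, $p$ and $Y$ violate Definition 1.1, with $r(p)=0$. Take the discs $u_t$ of (F4) in a neighborhood of $p$ that is contained in $V$ and in which $r\le0$ on $M$. For $t>0$ they lie in $V\setminus M$. So the distance from $u_t(0)$ to $u_t(\frac12)$ in $V\setminus M$ is bounded. As $t\to0$, the point $u_t(\frac12)$ tends to a point of $V\setminus M$, while $u_t(0)\to p$. This contradicts (c).

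*(a)⇒(b).* This is known ([Ro], [El]), and we recall Rosay's function for completeness. Write $M=\{g=0\}$ locally, with $g$ complex valued and with $dg$ nonzero and complex linear along $M$. Then

$$|dg(JY)-i\,dg(Y)|\le C|g||Y|.$$

Since $M$ contains discs in all its tangent directions, $L_g$ vanishes on $TM$. Hence

$$|L_g(Y)|\le C|Y|\big(|dg(Y)|+|g||Y|\big).$$

Off $M$, put $t=-\log|g|$, which we may assume is at least 1, and $m=|dg(Y)|/|g|$. Computing the Laplacian along a disc gives $L_{\log|g|}(Y)\ge-C|Y|(|Y|+m)$. By (1.2),

$$L_{-\log t}(Y)\ \ge\ -\frac{C|Y|(|Y|+m)}{t}+\frac{\frac12m^2-C|Y|^2}{t^2}\ \ge\ -C'|Y|^2.$$

So for large $A$, the function $-\log t+A|x|^2$ is plurisubharmonic near the origin of the chart. It equals $-\infty$ on $M$. Q.E.D.

## §5. Topological surfaces in dimension 4

In this section $n=2$, and $\pi(z,w)=z$ is the projection of an adapted chart $G\times\Delta$.

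**5.a. Openness of the projection.**

**Lemma 5.1.** *Let $M$ be closed and pseudoconcave in $G\times\Delta$. If the fibers of $\pi|_M$ are totally disconnected, then $\pi|_M$ is open.*

**Proof.** Let $(z_0,w_0)\in M$. The fiber over $z_0$ is closed and totally disconnected. So $w_0$ has arbitrarily small open neighborhoods $\Delta'\Subset\Delta$ with $\{z_0\}\times\partial\Delta'$ disjoint from $M$. For a small disc $G'$ centered at $z_0$, the set $\overline{G'}\times\partial\Delta'$ is also disjoint from $M$. Let $K=M\cap(\overline{G'}\times\overline{\Delta'})$. We must show that $\pi(K)$ is a neighborhood of $z_0$.

If it is not, choose $z_1\notin\pi(K)$ with $|z_1-z_0|<\frac12\operatorname{dist}(z_0,\partial G')$, and put

$$h=-|z-z_1|^2,\qquad k=e^{A\operatorname{Re}w},\qquad r=h+\varepsilon k.$$

The maximum of $h$ on $K$ is attained only in $G'\times\Delta'$. So for fixed $A$ and small $\varepsilon>0$, the maximum of $r$ on $K$ is attained at a point $p_\varepsilon\in G'\times\Delta'$. This is a local maximum of $r|_M$.

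On $K$ the form $dh$ is bounded away from zero. Hence the map $\xi\mapsto(dh(\xi),dh(J_0\xi))$ is uniformly invertible on $\mathbb R^2$. By (4.1), for small $\varepsilon$ there is a complex tangent vector $Y=(\xi,1)$ for $r$ at $p_\varepsilon$ with $|\xi|\le C\varepsilon Ak$. Here and below $C$ does not depend on $A$ or $\varepsilon$.

The vertical discs give $L_h(0,1)=0$ and $L_k(0,1)=A^2k$. Therefore

$$L_r(Y)\ \ge\ \varepsilon k\,(A^2-CA)-C_A\,\varepsilon^2.$$

Choose $A>C$ and then $\varepsilon$ small. The right hand side is then positive, which contradicts pseudoconcavity. Q.E.D.

**5.b. Proof of Theorem 1.**

By Proposition 2.1, $M$ is pseudoconcave. Let $p\in M$, and let $\psi\not\equiv-\infty$ be plurisubharmonic near $p$ and equal to $-\infty$ on $M$. Take the adapted chart of Lemma 1.2.

Each fiber of $\pi|_M$ is a closed polar subset of $\Delta$, so it is totally disconnected. By Lemma 5.1, $\pi|_M$ is open. We now apply Stoilow's theorem [St]: a continuous open map between surfaces with totally disconnected fibers is locally equivalent, by homeomorphisms of source and target, to $\zeta\mapsto\zeta^k$.

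Thus $p$ has a neighborhood $N$ in $M$, homeomorphic to a disc, such that $\pi$ is a local homeomorphism on $N\setminus\{p\}$. Near each point of $N\setminus\{p\}$, the set $M$ is a pseudoconcave continuous graph. By Proposition 4.1, $N\setminus\{p\}$ is a smooth $J$-complex curve.

As a Riemann surface, $N\setminus\{p\}$ is doubly connected. After shrinking $N$, it is the image of an injective $J$-holomorphic map

$$u:\{\rho<|\zeta|<1\}\to X,\qquad u(\zeta)\to p\ \text{ as }|\zeta|\to\rho,$$

for some $\rho\ge0$. Take coordinates $x$ centered at $p$ with $J(0)$ standard. By (F1), we may assume that $\log|u|+A|u|$ is subharmonic. It is finite and tends uniformly to $-\infty$ as $|\zeta|\to\rho$. Its circular means are convex in $\log|\zeta|$, so $\rho=0$.

The bounded subharmonic function $|u|^2$ extends subharmonically across $0$. Its Laplacian therefore has finite mass near $0$. By (F1), this mass dominates a constant multiple of the area of $u$, so $u$ has finite area near $0$. The standard symplectic form tames $J$ near $p$. By the removal of singularities [McD-S, Theorem 4.1.2], $u$ extends to a $J$-holomorphic map on $\mathbb D$. This map is injective and its image is $N$. Q.E.D.
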